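\documentclass[12pt,reqno]{amsproc}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Question}{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\A{\mathcal A}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\PP{\mathcal P}
\def\Q{\mathcal Q}
\def\R{\mathcal R}
\def\U{\mathcal U}
\def\Z{\mathcal Z}
\def\CCC{\mathbb C}
\def\FFF{\mathbb F}
\def\NNN{\mathbb N}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Reducible operators in type ${\rm II}_1$ factors with property $\Gamma$}
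\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shen and Shi proved that the reducible operators in a non-$\Gamma$ type ${\rm II}_1$ factor are nowhere dense in the operator norm, and asked whether they are dense in a separable factor with property $\Gamma$. We show that in every type ${\rm II}_1$ factor they are either dense or nowhere dense, and that both cases occur among separable factors with property $\Gamma$.

They are dense in every McDuff factor, so Halmos' eighth problem has an affirmative answer in the hyperfinite type ${\rm II}_1$ factor. In fact, a type ${\rm II}_1$ factor is McDuff if and only if its $k$-divisible operators are norm dense, if and only if it is separably $\Z$-stable as a $C^*$-algebra. In the other direction, we extend the theorem of Shen and Shi to factors having a regular subalgebra with spectral gap whose relative commutant is separable and not of type ${\rm II}_1$. Some of these factors have property $\Gamma$.
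\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a factor with identity $I$. An operator $x\in\M$ is called \emph{reducible} if it commutes with a projection in $\M$ other than $0$ and $I$. We write $\Red(\M)$ for the set of such operators. Unless another topology is named, density refers to the operator norm. A von Neumann algebra is called \emph{separable} when its predual is separable.

The eighth of Halmos' ten problems \cite{Hal} asks whether $\Red(\B(\mathcal H))$ is dense in $\B(\mathcal H)$ for a separable infinite-dimensional Hilbert space $\mathcal H$. Voiculescu \cite{Voi} proved that it is. Sherman \cite{Sherman} raised the same problem for factors of types II and III, and Hadwin, Ma and Shen \cite{HMS} obtained density in all separable properly infinite factors.

Finite factors behave differently. A type ${\rm II}_1$ factor $(\M,\tau)$ has \emph{property $\Gamma$} \cite{MvN} if each finite subset of $\M$ commutes, up to an arbitrarily small error in the norm $\|x\|_2=\tau(x^*x)^{1/2}$, with a unitary of trace zero. Shen and Shi \cite[Theorem 6.6]{ShenShi} proved that if $\M$ does not have property $\Gamma$, then $\Red(\M)$ is nowhere dense and not closed. They left the following open.

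\begin{Question}
Is $\Red(\M)$ dense in $\M$ when $\M$ is a separable type ${\rm II}_1$ factor with property $\Gamma$?
\end{Question}

To our knowledge, the answer was not known for any such factor. For the hyperfinite type ${\rm II}_1$ factor $\R$, generated by the unitaries $u,v$ of an irrational rotation algebra, Fang, Jiang, Ma and Shi \cite[Proposition 3.6]{FJMS} recently showed that the elements of the subalgebra $C^*(u,W^*(v))$ are limits of reducible operators. For general elements there is no norm approximation by matrices to rely on, since $\R$ is not even quasidiagonal \cite{Ozawa}. Ando and Goldbring \cite{AG} have shown that property $\Gamma$ can be tested on three contractions at a fixed tolerance, but their result concerns the $2$-norm.

Our main result extends the theorem of Shen and Shi and answers the Question. The notions of McDuff factor, regularity and spectral gap are recalled in Section 2.

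\vspace{0.2cm}
{T{\scriptsize HEOREM}} \ref{main}.
{\itshape Let $\M$ be a type ${\rm II}_1$ factor. Then $\Red(\M)$ is either dense, or nowhere dense and not closed.
\begin{enumerate}[label={\rm(\roman*)}]
\item The first case holds if $\M$ is McDuff, in particular if $\M=\R$.
\item The second case holds if $\M$ has a regular von Neumann subalgebra $\Q$ with spectral gap such that $\Q'\cap\M$ is separable and not of type ${\rm II}_1$.
\end{enumerate}
The hypothesis of {\rm(ii)} is satisfied by all non-$\Gamma$ factors and by some separable factors with property $\Gamma$.}

\vspace{0.1in}

Thus the answer to the Question is negative in general and affirmative for $\R$. The proof has three steps.

\vspace{0.1in}

\noindent\textbf{Step One.} We show that one may work with finite sets instead of single operators. For non-$\Gamma$ factors this step relies on \cite[Theorem 6.6]{ShenShi}, which we do not reprove.

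\vspace{0.2cm}
{T{\scriptsize HEOREM}} \ref{dichotomy}.
{\itshape For a type ${\rm II}_1$ factor $\M$, the following are equivalent:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\Red(\M)$ is not dense.
\item There are a finite set $F\subseteq\M$ and $c>0$ such that $\max_{x\in F}\|xp-px\|\ge c$ for every projection $p\ne0,I$ in $\M$.
\item $\Red(\M)$ is nowhere dense and not closed.
\end{enumerate}}

\vspace{0.1in}

\noindent\textbf{Step Two.} In a McDuff factor, a matrix subalgebra that almost commutes with given operators in the $2$-norm can be moved slightly, in the $2$-norm, so as to almost commute with them in the operator norm (Proposition \ref{stability}). This leads to a characterization of McDuff factors. Following \cite{Sherman}, call $x\in\M$ \emph{$k$-divisible} if it commutes with a unital $*$-subalgebra of $\M$ isomorphic to $M_k(\CCC)$.

\vspace{0.2cm}
{T{\scriptsize HEOREM}} \ref{mcduff}.
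{\itshape For a type ${\rm II}_1$ factor $\M$, the following are equivalent:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\M$ is McDuff.
\item For every finite set $F\subseteq\M$ and $\varepsilon>0$, there is a subfactor $\R_0\cong\R$ such that $\dist_{\|\cdot\|}(x,\R_0'\cap\M)<\varepsilon$ for all $x\in F$.
\item For every $k\ge2$, the $k$-divisible operators are dense in $\M$.
\item For some $k\ge2$, the $k$-divisible operators are dense in $\M$.
\item As a $C^*$-algebra, $\M$ is separably $\Z$-stable.
\end{enumerate}}

\vspace{0.1in}

Here $\Z$ is the Jiang--Su algebra. For $\M=\R$, statement (iii) answers a question of Sherman \cite{Sherman}, and (v) answers a question recorded by Schafhauser, Tikuisis and White \cite[after Problem XCIII]{STW}.

\vspace{0.1in}

\noindent\textbf{Step Three.} We find an obstruction that is compatible with property $\Gamma$. Under a spectral gap relative to an abelian subalgebra $\A$, the conditional expectation onto $\A$ of an almost reducing projection is close to a projection in the operator norm. An ergodic automorphism of $\A$ then forces triviality (Proposition \ref{obstruction}). Example \ref{example} gives an explicit factor with property $\Gamma$ to which this applies.

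\vspace{0.1in}

For separable factors generated by an increasing sequence of regular subalgebras with spectral gap, these results give a complete answer: $\Red(\M)$ is dense exactly when $\M$ is McDuff (Corollary \ref{classification}). We have not been able to decide whether this equivalence holds for all separable type ${\rm II}_1$ factors.

Section 2 fixes notation and collects known facts. Steps One, Two and Three are carried out in Sections 3, 4 and 5 respectively.

\section{Preliminaries and Notation}

From now on $\M$ is a type ${\rm II}_1$ factor with trace $\tau$, not assumed to be separable. Subalgebras contain $I$. We write $[x,y]=xy-yx$, and $C^*(F)$ for the unital $C^*$-algebra generated by $F$. The trace-preserving conditional expectation onto a von Neumann subalgebra $\N$ is denoted by $E_{\N}$.

Let $\M^\omega$ be the tracial ultrapower of $\M$ along a free ultrafilter $\omega$ on $\NNN$. Unitaries and finite systems of matrix units with diagonal sum $I$ in $\M^\omega$ lift to sequences of the same kind in $\M$. A self-adjoint element lifts to a sequence of self-adjoint elements with the same norm bound. See \cite[Appendix A]{SS}.

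Suppose that $\D\subseteq\M$ is a copy of $M_k(\CCC)$ and $\N=\D'\cap\M$. Let $W_{\D}$ be the set of the $k^2$ unitaries $a^sb^t$, $0\le s,t<k$, where $a,b\in\D$ are the clock and shift matrices. Then $E_{\N}(z)=k^{-2}\sum_{w\in W_{\D}}wzw^*$. Since $I\in W_{\D}$, we have
\begin{equation}\label{weyl}
z^*z\le k^2E_{\N}(z^*z),\qquad
\|z-E_{\N}(z)\|_2\le\max_{w\in W_{\D}}\|[w,z]\|_2\qquad(z\in\M).
\end{equation}
In particular, $\D'\cap\M^\omega=\N^\omega$.

\begin{definition}
For $k\ge2$, we say that $\M$ satisfies $(D_k)$ if every finite subset of $\M$ commutes with a unital copy of $M_k(\CCC)$ in $\M^\omega$. We call $\M$ \emph{McDuff} if it satisfies $(D_2)$.
\end{definition}

For separable $\M$, this is equivalent to $\M\cong\M\overline\otimes\R$ by \cite{McDuff}. If $\M$ satisfies $(D_k)$, then so does the relative commutant $\N$ of a matrix subalgebra $\D$: apply $(D_k)$ to $F\cup W_{\D}$ for a finite set $F\subseteq\N$.

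\begin{definition}
A von Neumann subalgebra $\Q\subseteq\M$ is \emph{regular} if the unitaries $w\in\M$ with $w\Q w^*=\Q$ generate $\M$. It has \emph{spectral gap} in $\M$ {\rm(see \cite{Popa})} if there are unitaries $u_1,\ldots,u_m\in\Q$ and $\kappa>0$ such that
\[
\|z-E_{\Q'\cap\M}(z)\|_2\le\kappa\max_j\|[u_j,z]\|_2\qquad(z\in\M).
\]
\end{definition}

A non-$\Gamma$ factor has spectral gap in itself, by \cite[Theorem 2.1]{Connes}; see also \cite[Corollary 4.11]{ShenShi}. We need two facts about property $\Gamma$. The first is due to Dixmier \cite{Dixmier}, with the nonseparable case reduced to the separable one by \cite[Proposition 7.1]{CPSS}. For the second, see \cite[Lemma 2.5]{ShenShi}.

\begin{lemma}\label{gamma}
Suppose that $\M$ has property $\Gamma$.
\begin{enumerate}[label={\rm(\roman*)}]
\item For every finite set $F\subseteq\M$, $n\in\NNN$ and $\eta>0$, there are mutually orthogonal projections $p_1,\ldots,p_n$ of trace $1/n$ such that $\|x-\sum_jp_jxp_j\|_2<\eta$ for all $x\in F$.
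\item $e\M e$ has property $\Gamma$ for every nonzero projection $e\in\M$.
\end{enumerate}
\end{lemma}

\begin{definition}
A nonempty finite set $F\subseteq\M$ is \emph{uniformly irreducible} if
\[
\inf\Big\{\max_{x\in F}\|[x,p]\| : p\in\M\text{ is a projection},\ p\ne0,I\Big\}>0.
\]
An operator $x$ is uniformly irreducible if $\{x\}$ is. A \emph{reducing sequence} for $F$ is a bounded sequence $(q_n)$ of self-adjoint elements of $\M$ such that $\|q_n^2-q_n\|\to0$ and $\|[x,q_n]\|\to0$ for all $x\in F$. It is \emph{trivial} if $\|q_n-t_nI\|\to0$ for some $t_n\in\{0,1\}$.
\end{definition}

\begin{lemma}\label{basic}
Let $F$ and $G$ be nonempty finite subsets of $\M$.
\begin{enumerate}[label={\rm(\roman*)}]
\item An operator is uniformly irreducible if and only if it is not in the closure of $\Red(\M)$.
\item Uniform irreducibility of $F$ is preserved by sufficiently small norm perturbations of its elements.
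\item $F$ is uniformly irreducible if and only if all its reducing sequences are trivial.
\item If $F$ is uniformly irreducible and $F\subseteq C^*(G)$, then $G$ is uniformly irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
For a projection $p$ we have $\|[x,p]-[y,p]\|\le2\|x-y\|$ and
\[
\|x-pxp-(I-p)x(I-p)\|=\|[x,p]\|.
\]
These give (i) and (ii). By functional calculus, a reducing sequence differs from a sequence of projections by a sequence tending to zero. A nontrivial projection has distance $1$ from both $0$ and $I$, so (iii) follows. Finally, for a reducing sequence $(q_n)$, the set of all $x$ with $\|[x,q_n]\|\to0$ is a unital $C^*$-algebra. Hence (iii) implies (iv).
\end{proof}

\section{A dichotomy for reducible operators in type \texorpdfstring{${\rm II}_1$}{II1} factors}

This section is devoted to the following theorem.

\begin{theorem}\label{dichotomy}
For a type ${\rm II}_1$ factor $\M$, the following are equivalent:
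\begin{enumerate}[label={\rm(\roman*)}]
\item $\Red(\M)$ is not dense.
\item $\M$ contains a uniformly irreducible finite set.
\item $\Red(\M)$ is nowhere dense and not closed.
\end{enumerate}
\end{theorem}

Three lemmas precede the proof. The first shows the advantage of finite sets: they pass to corners.

\begin{lemma}\label{corner}
If $\M$ contains a uniformly irreducible finite set, then so does $e\M e$ for every nonzero projection $e\in\M$.
\end{lemma}

\begin{proof}
Let $F\subseteq\M$ be uniformly irreducible. Choose partial isometries $v_1=e,v_2,\ldots,v_r$ with $v_j^*v_j\le e$ and $\sum_jv_jv_j^*=I$. Put
\[
G=\{v_j^*xv_l : x\in F\cup\{I\},\ 1\le j,l\le r\}\subseteq e\M e.
\]
Let $(q_n)$ be a reducing sequence for $G$ in $e\M e$, and set $a_n=\sum_jv_jq_nv_j^*$. Since $\|[v_j^*v_j,q_n]\|\to0$,
\[
a_n^2-a_n=\sum_jv_j(q_nv_j^*v_jq_n-q_n)v_j^*\longrightarrow0.
\]
For $x\in F$ we also have $[x,a_n]=\sum_{j,l}v_j[v_j^*xv_l,q_n]v_l^*\to0$. Thus $(a_n)$ is a reducing sequence for $F$, and so it is trivial. As $q_n=ea_ne$, the sequence $(q_n)$ is trivial in $e\M e$.
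\end{proof}

The next lemma is an operator norm counterpart of the single generation of separable factors with property $\Gamma$, due to Ge and Popa \cite{GePopa}. Storing many operators in the entries of one matrix is a classical device; see for instance \cite{OZ}.

\begin{lemma}\label{single}
Suppose that $\M$ has property $\Gamma$. For every finite set $F\subseteq\M$ and $\varepsilon>0$, there is $z\in\M$ such that $\dist_{\|\cdot\|}(x,C^*(z))\le\varepsilon$ for all $x\in F$.
\end{lemma}

\begin{proof}
We may assume that $F$ consists of $m$ self-adjoint elements. Let $n=6m+3$, so that $3mn\le(n-1)(n-2)/2$. By Lemma \ref{gamma}(i), there are matrix units $\{e_{jl}\}_{j,l=1}^n$ with $\sum_je_{jj}=I$ such that
\[
s_x=x-\sum_je_{jj}xe_{jj}\quad\text{satisfies}\quad\|s_x\|_2^2\le\varepsilon^2/n\qquad(x\in F).
\]
Let $f_x$ be the spectral projection of $|s_x|$ for $(\varepsilon,\infty)$. Then $\tau(f_x)\le1/n$ and $\|s_x-s_xf_x\|\le\varepsilon$. Choose a partial isometry $v_x$ with $v_xv_x^*=f_x$ and $v_x^*v_x\le e_{11}$. The operator
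\[
\tilde x=\sum_je_{jj}xe_{jj}+(s_xv_x)v_x^*
\]
is within $\varepsilon$ of $x$. It belongs to the $*$-algebra generated by the matrix units and the elements
\[
e_{1j}xe_{j1},\qquad e_{1j}v_x,\qquad e_{1j}s_xv_x\qquad(1\le j\le n,\ x\in F)
\]
of $e_{11}\M e_{11}$. There are at most $3mn$ of these elements. Adding zeros if necessary, list them as $c_{jl}$, $2\le j<l\le n$. Define
\[
a=\sum_{j=1}^nje_{jj},\qquad
d=\sum_{l=2}^ne_{1l}+\sum_{2\le j<l\le n}e_{j1}c_{jl}e_{1l},\qquad
z=a+i(d+d^*).
\]
Then $C^*(z)$ contains $a$ and $d+d^*$. It therefore contains each $e_{jj}$, each $e_{1l}=e_{11}(d+d^*)e_{ll}$ with $l\ge2$, and each $c_{jl}=e_{1j}(d+d^*)e_{l1}$. Hence $\tilde x\in C^*(z)$ for all $x\in F$.
\end{proof}

The third lemma is essentially a special case of \cite[Proposition 6.5]{ShenShi}. We include a short version of that argument.

\begin{lemma}\label{spread}
If every nonzero corner $e\M e$ contains an operator that is uniformly irreducible in $e\M e$, then $\Red(\M)$ is nowhere dense.
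\end{lemma}

\begin{proof}
Let $a,b\in\M$ be self-adjoint and $\varepsilon>0$. Apply the spectral theorem first to $a$, and then to the compressions of $b$ by the resulting projections. We obtain nonzero projections $p_1,\ldots,p_r$ with sum $I$, distinct real numbers $\lambda_j$, and real numbers $\mu_j$ such that
\[
\Big\|a-\sum_j\lambda_jp_j\Big\|<\varepsilon,\qquad\|p_jbp_j-\mu_jp_j\|<\varepsilon.
\]
For $j\ge2$, choose $c_j\in p_1\M p_j$ with $\|c_j\|<\varepsilon/r$ and $d_j=p_1bp_j+c_j\ne0$. Choose self-adjoint $a_j,b_j\in p_j\M p_j$ such that $a_j+ib_j$ is uniformly irreducible in $p_j\M p_j$. After scaling, we may assume that $\|a_j\|,\|b_j\|<\varepsilon$ and that the elements $\lambda_jp_j+a_j$ have pairwise disjoint spectra in their respective corners. Put
\[
a'=\sum_j(\lambda_jp_j+a_j),\qquad
b'=\sum_j(\mu_jp_j+b_j)+\sum_{j\ne l}p_jbp_l+\sum_{j\ge2}(c_j+c_j^*).
\]
Then $y=a'+ib'$ is within $6\varepsilon$ of $a+ib$, and $C^*(y)$ contains all the $p_j$, $a_j$, $b_j$ and $d_j$.

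Let $(q_n)$ be a reducing sequence for $y$. Then $(p_jq_np_j)_n$ is a reducing sequence for $a_j+ib_j$ in $p_j\M p_j$. Hence $\|q_n-\sum_jt_{n,j}p_j\|\to0$ for some $t_{n,j}\in\{0,1\}$. Since $\|[d_j,q_n]\|\to0$ and $0\ne d_j\in p_1\M p_j$, we have $t_{n,j}=t_{n,1}$ for large $n$. Thus $(q_n)$ is trivial, and $y$ lies outside the closure of $\Red(\M)$ by Lemma \ref{basic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Clearly (iii) implies (i), and (i) implies (ii) by Lemma \ref{basic}(i). Assume (ii). If $\M$ is non-$\Gamma$, then (iii) is \cite[Theorem 6.6]{ShenShi}. Suppose that $\M$ has property $\Gamma$. By Lemmas \ref{gamma}(ii) and \ref{corner}, each nonzero corner has property $\Gamma$ and contains a uniformly irreducible finite set. By Lemma \ref{single} and Lemma \ref{basic}(ii),(iv), it contains a uniformly irreducible operator. Lemma \ref{spread} now shows that $\Red(\M)$ is nowhere dense.

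Take $x\notin\Red(\M)$. Then $\N=W^*(x)$ is a separable type ${\rm II}_1$ factor with $\N'\cap\M=\CCC I$. By \cite[Proposition 5.4(i)]{ShenShi}, a singly generated type ${\rm II}_1$ factor $\N$ has a generator in the closure of $\Red(\N)$. Such a generator is in the closure of $\Red(\M)$ but not in $\Red(\M)$. So $\Red(\M)$ is not closed.
\end{proof}

\section{Density of reducible operators in McDuff factors}

Suppose that $x$ is close in the $2$-norm to the commutant of a matrix algebra $\D$. Up to a small error in the operator norm, the failure of commutation is then supported on a projection of small trace. On this projection we exchange $\D$ with a second, more central, matrix algebra, and away from it we leave $\D$ unchanged. The passage between the two regions is made gradually, in the spirit of Berg's technique \cite{Berg}, along a path from the identity to the tensor flip (compare \cite{ER}). Iterating this step will produce exact commutation.

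The gradual passage is governed by the following cut-off. It is a quantitative form of the quasicentral approximate units of \cite{Arveson}, which are used for ideals of tracially small sequences in \cite{KR}.

\begin{lemma}\label{cutoff}
Let $y_1,\ldots,y_m$ be self-adjoint elements of a type ${\rm II}_1$ factor $\N$, let $q\in\N$ be a projection, and let $L\in\NNN$. There is $h\in\N$ such that $0\le h\le I$, $hq=q$, and
\[
\|h\|_2^2\le(m+1)^L\tau(q),\qquad\|[h,y_j]\|\le2\|y_j\|/L\quad(1\le j\le m).
\]
\end{lemma}

\begin{proof}
Put $q_0=q$, and let $q_{l+1}$ be the supremum of $q_l$ and the range projections of $y_1q_l,\ldots,y_mq_l$. Then $\tau(q_{l+1})\le(m+1)\tau(q_l)$. Put $d_0=q_0$, $d_l=q_l-q_{l-1}$ for $1\le l<L$, and $d_L=I-q_{L-1}$. Define
\[
h=\sum_{l=0}^L(1-l/L)\,d_l.
\]
Then $hq=q$ and $0\le h\le q_{L-1}$, which gives the bound on $\|h\|_2$. Since $y_j$ is self-adjoint and $y_jq_l=q_{l+1}y_jq_l$, we have $d_ly_jd_{l'}=0$ whenever $|l-l'|\ge2$. Therefore $[h,y_j]=(t_j^*-t_j)/L$, where $t_j=\sum_{l<L}d_{l+1}y_jd_l$ has norm at most $\|y_j\|$.
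\end{proof}

\begin{lemma}\label{step}
For $m\ge1$, $k\ge2$ and $\varepsilon>0$, there is $\eta=\eta(m,k,\varepsilon)>0$ with the following property. Suppose that $\M$ satisfies $(D_k)$, that $\D\subseteq\M$ is a copy of $M_k(\CCC)$, and that $\N=\D'\cap\M$. Let $x_1,\ldots,x_m\in\M$ be self-adjoint with
\[
\|x_j\|\le2,\qquad\|x_j-E_{\N}(x_j)\|_2<\eta.
\]
Then for every $\eta'>0$ there are a unitary $v\in\M$ and self-adjoint elements $x_1',\ldots,x_m'\in\M$ such that
\[
\|v-I\|_2<\varepsilon,\qquad\|v^*x_jv-x_j'\|\le\varepsilon,\qquad\|x_j'-E_{\N}(x_j')\|_2<\eta'.
\]
\end{lemma}

\begin{proof}
Choose an integer $L\ge17/\varepsilon$, and then $\eta>0$ with
\begin{equation}\label{eta}
\pi kL\sqrt m\,(m+1)^{L/2}\,\eta<\varepsilon.
\end{equation}
Write $x_j=y_j+s_j$, where $y_j=E_{\N}(x_j)$. Let $b=k^2\sum_jE_{\N}(s_j^2)$, and let $q\in\N$ be the spectral projection of $b$ for $(L^{-2},\infty)$. Then $\tau(q)\le L^2\tau(b)\le L^2k^2m\eta^2$. By \eqref{weyl} we have $s_j^2\le b$, so
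\begin{equation}\label{tail}
\|s_j(I-q)\|\le\|(I-q)b(I-q)\|^{1/2}\le1/L.
\end{equation}
Apply Lemma \ref{cutoff} in $\N$. In view of \eqref{eta}, we obtain a positive contraction $h\in\N$ with
\begin{equation}\label{h}
hq=q,\qquad\pi\|h\|_2<\varepsilon,\qquad\|[h,y_j]\|\le4/L.
\end{equation}

Let $\{e_{st}\}$ be matrix units for $\D$. By $(D_k)$, there is a unital copy of $M_k(\CCC)$ in $\M^\omega$, with matrix units $\{f_{st}\}$, that commutes with $\D$, with $h$, and with all $x_j$ and $y_j$. The flip
\[
\sigma=\sum_{s,t=1}^ke_{st}f_{ts}
\]
is a self-adjoint unitary with $\sigma f_{st}\sigma=e_{st}$. It commutes with $h$ and with all $y_j$, because these lie in $\N$. Let $g$ be the projection $(I-\sigma)/2$, and define a unitary in $\M^\omega$ by
\[
V=(I-g)+\exp(i\pi h)\,g.
\]
By \eqref{h}, we have $\|V-I\|_2\le\pi\|h\|_2<\varepsilon$ and
\begin{equation}\label{ypart}
\|V^*y_jV-y_j\|\le\|[y_j,\exp(i\pi h)]\|\le\pi\|[y_j,h]\|\le4\pi/L.
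\end{equation}
Since $q\exp(i\pi h)=-q$,
\[
V-\sigma=(I+\exp(i\pi h))g=(I-q)(I+\exp(i\pi h))g.
\]
Thus \eqref{tail} gives $\|s_j(V-\sigma)\|\le2/L$. As $s_j$ is self-adjoint,
\begin{equation}\label{spart}
\|V^*s_jV-\sigma s_j\sigma\|=\|V^*s_j(V-\sigma)+(V-\sigma)^*s_j\sigma\|\le4/L.
\end{equation}

The element $s_j$ commutes with every $f_{st}$, so $\sigma s_j\sigma$ commutes with every $e_{st}$. Hence
\[
Z_j=y_j+\sigma s_j\sigma\in\D'\cap\M^\omega.
\]
By \eqref{ypart} and \eqref{spart}, the self-adjoint element $V^*x_jV-Z_j$ has norm at most $(4\pi+4)/L\le\varepsilon$. Lift it to a sequence $(r_{j,n})_n$ of self-adjoint elements of $\M$ of norm at most $\varepsilon$, and lift $V$ to a sequence of unitaries $(v_n)$. The sequence $x_{j,n}=v_n^*x_jv_n-r_{j,n}$ represents $Z_j$. By \eqref{weyl},
\[
\lim_{n\to\omega}\|x_{j,n}-E_{\N}(x_{j,n})\|_2=0,\qquad\text{while}\qquad\lim_{n\to\omega}\|v_n-I\|_2<\varepsilon.
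\]
Take $v=v_n$ and $x_j'=x_{j,n}$ for a suitable $n$.
\end{proof}

The number $\eta$ does not depend on the operators, and $\eta'$ is arbitrary. This allows us to iterate the lemma.

\begin{proposition}\label{stability}
For $m\ge1$, $k\ge2$ and $0<\varepsilon<1$, there is $\eta>0$ with the following property. Suppose that $\M$ satisfies $(D_k)$, that $\D\subseteq\M$ is a copy of $M_k(\CCC)$, and that $\N=\D'\cap\M$. If $x_1,\ldots,x_m\in\M$ are self-adjoint contractions with $\|x_j-E_{\N}(x_j)\|_2<\eta$, then there are a unitary $u\in\M$ and self-adjoint elements $z_1,\ldots,z_m\in u\N u^*$ such that
\[
\|u-I\|_2\le\varepsilon,\qquad\|x_j-z_j\|\le\varepsilon\quad(1\le j\le m).
\]
\end{proposition}

\begin{proof}
Let $\varepsilon_n=2^{-n}\varepsilon$, let $\eta_n=\eta(m,k,\varepsilon_n)$ be given by Lemma \ref{step}, and take $\eta=\eta_1$. Starting from $x_j^{(0)}=x_j$, the lemma produces unitaries $v_n$ and self-adjoint elements $x_j^{(n)}$, for $n\ge1$, such that
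\begin{gather*}
\|v_n-I\|_2<\varepsilon_n,\qquad\|v_n^*x_j^{(n-1)}v_n-x_j^{(n)}\|\le\varepsilon_n,\\
\|x_j^{(n)}-E_{\N}(x_j^{(n)})\|_2<\min\{\eta_{n+1},1/n\}.
\end{gather*}
The induction continues because $\|x_j^{(n)}\|\le1+\varepsilon_1+\cdots+\varepsilon_n\le2$.

Put $u_0=I$ and $u_n=v_1\cdots v_n$. Since $\|u_n-u_{n-1}\|_2<\varepsilon_n$, the sequence $(u_n)$ converges in the $2$-norm to a unitary $u\in\M$ with $\|u-I\|_2\le\varepsilon$. Moreover,
\[
\|u_nx_j^{(n)}u_n^*-u_{n-1}x_j^{(n-1)}u_{n-1}^*\|\le\varepsilon_n.
\]
So $u_nx_j^{(n)}u_n^*$ converges in the operator norm to a self-adjoint element $z_j$ with $\|z_j-x_j\|\le\varepsilon$. It follows that $x_j^{(n)}\to u^*z_ju$ in the $2$-norm. Since $\|x_j^{(n)}-E_{\N}(x_j^{(n)})\|_2\to0$, we conclude that $u^*z_ju\in\N$.
\end{proof}

A $C^*$-algebra is \emph{separably $\Z$-stable} if each of its norm separable subsets lies in a norm separable $C^*$-subalgebra $\B$ with $\B\cong\B\otimes\Z$. Let $\U$ be the CAR algebra. We use the following standard facts. The algebra $\Z$ is unital, simple and infinite-dimensional, has a unique tracial state, and satisfies $\Z\cong\Z^{\otimes\infty}$ and $\U\otimes\Z\cong\U$ \cite{JS}. If $\B$ is a norm separable unital $C^*$-algebra and $\U$ embeds unitally in $\B'\cap(\ell^\infty(\B)/c_0(\B))$, then $\B\cong\B\otimes\U$ \cite[Section 2]{TW}.

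\begin{theorem}\label{mcduff}
For a type ${\rm II}_1$ factor $\M$, the following are equivalent:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\M$ is McDuff.
\item For every finite set $F\subseteq\M$ and $\varepsilon>0$, there is a subfactor $\R_0\cong\R$ such that $\dist_{\|\cdot\|}(x,\R_0'\cap\M)<\varepsilon$ for all $x\in F$.
\item For every $k\ge2$, the $k$-divisible operators are dense in $\M$.
\item For some $k\ge2$, the $k$-divisible operators are dense in $\M$.
\item As a $C^*$-algebra, $\M$ is separably $\Z$-stable.
\end{enumerate}
In particular, $\Red(\M)$ is dense in every McDuff factor $\M$.
\end{theorem}

\begin{proof}
(i) $\Rightarrow$ (ii). We show that $(D_k)$, for any one $k\ge2$, implies (ii). By lifting matrix units from $\M^\omega$, each finite subset of $\M$ is arbitrarily close in the $2$-norm to the relative commutant of some copy of $M_k(\CCC)$. Applying Proposition \ref{stability} to the rescaled real and imaginary parts, we see that the same is true in the operator norm.

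Thus there are a copy $\D_1$ of $M_k(\CCC)$ and, for each $x\in F$, an element $x^{(1)}\in\N_1=\D_1'\cap\M$ with $\|x-x^{(1)}\|<\varepsilon/2$. The factor $\N_1$ again satisfies $(D_k)$. Inductively we obtain copies $\D_n\subseteq\N_{n-1}$ of $M_k(\CCC)$ and elements $x^{(n)}\in\N_n=\D_n'\cap\N_{n-1}$ with $\|x^{(n)}-x^{(n-1)}\|<2^{-n}\varepsilon$. The commuting algebras $\D_n$ generate a subfactor $\R_0\cong\R$. The norm limit of $(x^{(n)})$ lies in $\bigcap_n\N_n=\R_0'\cap\M$, at distance less than $\varepsilon$ from $x$.

(ii) $\Rightarrow$ (i) and (ii) $\Rightarrow$ (iii) hold because $\R$ contains unital copies of all matrix algebras. The implication (iii) $\Rightarrow$ (iv) is clear.

(iv) $\Rightarrow$ (ii). Since $\Red(\M)$ is dense, $\M$ has property $\Gamma$ by \cite[Theorem 6.6]{ShenShi}. Given a finite set $F$ and $\varepsilon>0$, choose $z$ as in Lemma \ref{single}. Take $k$-divisible operators $z_n\to z$, and let $\{e_{st}^{(n)}\}$ be matrix units of a copy of $M_k(\CCC)$ commuting with $z_n$. The elements $y$ with $\max_{s,t}\|[y,e_{st}^{(n)}]\|\to0$ form a unital $C^*$-algebra containing $z$. Hence, for large $n$, we have $\|[x,e_{st}^{(n)}]\|<3\varepsilon$ for all $x\in F$ and all $s,t$. So $\M$ satisfies $(D_k)$, and (ii) follows from the first part of the proof.

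(ii) $\Rightarrow$ (v). Note that $\R$ contains $\U$ unitally. Starting from any norm separable subalgebra $\B_1$, we can therefore choose norm separable $C^*$-algebras $\B_1\subseteq\B_2\subseteq\cdots\subseteq\M$ with the following property. For each finite set $F\subseteq\B_n$ and $\varepsilon>0$, the algebra $\B_{n+1}$ contains a unital copy of $\U$ whose contractions commute with $F$ up to $\varepsilon$ in norm. Indeed, countably many pairs $(F,\varepsilon)$ suffice at each stage. Let $\B$ be the norm closure of $\bigcup_n\B_n$. Then $\U$ embeds unitally in $\B'\cap(\ell^\infty(\B)/c_0(\B))$. Hence $\B\cong\B\otimes\U\cong\B\otimes\U\otimes\Z\cong\B\otimes\Z$.

(v) $\Rightarrow$ (ii). The set $F\cup\{I\}$ lies in a $C^*$-subalgebra that we may identify with $\B\otimes\Z^{\otimes\infty}$. For large $n$, every $x\in F$ is at distance less than $\varepsilon$ from $\B\otimes\Z^{\otimes n}$. The latter algebra commutes with the $(n+1)$-st copy of $\Z$. The weak closure of this copy is a type ${\rm II}_1$ factor, since $\Z$ is infinite-dimensional and has a unique tracial state. It thus contains a subfactor $\R_0\cong\R$, as required.
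\end{proof}

\section{Nowhere density of reducible operators in factors with property \texorpdfstring{$\Gamma$}{Gamma}}

An operator norm bound on a commutator yields a $2$-norm bound on every projection, however small its trace. We use this to localize a spectral gap inequality over an abelian subalgebra. The last paragraph of the next proof is the comparison of norms from \cite[Section 5]{ShenShi}, which treats the case $\A=\CCC I$.

\begin{proposition}\label{obstruction}
Let $\A\subseteq\M$ be an abelian von Neumann subalgebra. Suppose that $u_1,\ldots,u_m\in\A'\cap\M$ and $\kappa\ge1$ satisfy
\begin{equation}\label{gap}
\|z-E_{\A}(z)\|_2\le\kappa\max_j\|[u_j,z]\|_2\qquad(z\in\M).
\end{equation}
Suppose that $w\in\M$ is a unitary with $w\A w^*=\A$ and $\{w\}'\cap\A=\CCC I$. If a projection $p\in\M$ satisfies
\[
\|[x,p]\|\le\frac1{3\kappa}\qquad\text{for all }x\in\{u_1,\ldots,u_m,w\},
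\]
then $p=0$ or $p=I$.
\end{proposition}

\begin{proof}
Let $a=E_{\A}(p)$. Then $0\le a\le I$ and $E_{\A}((p-a)^2)=a-a^2$. For a projection $f\in\A$, apply \eqref{gap} to $z=pf$. Since $E_{\A}(pf)=af$ and $[u_j,pf]=[u_j,p]f$, we obtain
\[
\tau((a-a^2)f)=\|(p-a)f\|_2^2\le\kappa^2\max_j\|[u_j,p]\|^2\,\tau(f)\le\tau(f)/9.
\]
As $f$ is arbitrary, $a-a^2\le I/9$. The spectrum of $a$ is therefore contained in $[0,1/4]\cup[3/4,1]$, and there is a projection $e\in\A$ with $\|a-e\|\le1/4$.

Because $w$ normalizes $\A$, we have $\|waw^*-a\|=\|E_{\A}(wpw^*-p)\|\le1/3$. Hence
\[
\|wew^*-e\|\le\tfrac14+\tfrac13+\tfrac14<1.
\]
The projections $wew^*$ and $e$ commute, so they are equal. Thus $e=0$ or $e=I$. Replacing $p$ by $I-p$ if necessary, we may assume that $e=0$, so that $a\le I/4$.

The commutator $[u_j,p]$ is the sum of the orthogonal vectors $[u_j,p]p$ and $p[u_j,p]$. So $\|[u_j,p]\|_2^2\le2\|[u_j,p]\|^2\tau(p)$. Applying \eqref{gap} to $z=p$ gives
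\[
\tfrac34\tau(p)=\tfrac34\tau(a)\le\tau(a-a^2)=\|p-a\|_2^2\le\tfrac29\tau(p).
\]
Therefore $p=0$.
\end{proof}

\begin{proposition}\label{regular}
Suppose that $\Q\subseteq\M$ is a regular von Neumann subalgebra with spectral gap, and that $\Q'\cap\M$ is separable and not of type ${\rm II}_1$. Then $\M$ contains a uniformly irreducible finite set.
\end{proposition}

\begin{proof}
Let $\PP=\Q'\cap\M$, let $\A$ be the center of $\PP$, and let $\mathcal G$ be the group of unitaries in $\M$ normalizing $\Q$. Then $\mathcal G$ normalizes $\PP$ and $\A$. Since $\mathcal G$ generates the factor $\M$, it acts ergodically on $\A$. By hypothesis, $\PP$ has a nonzero type ${\rm I}_k$ summand for some $k\in\NNN$. The corresponding central projection is $\mathcal G$-invariant, so it equals $I$. Hence $\PP$ contains a unital copy $\D$ of $M_k(\CCC)$ with $\D'\cap\PP=\A$.

Let $u_1,\ldots,u_m\in\Q$ and $\kappa$ witness the spectral gap, and let $\N=\D'\cap\M$. Then $E_{\A}=E_{\N}E_{\PP}$. By \eqref{weyl}, for $z\in\M$,
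\begin{equation}\label{combine}
\begin{aligned}
\|z-E_{\A}(z)\|_2&\le\|z-E_{\N}(z)\|_2+\|z-E_{\PP}(z)\|_2\\
&\le\max_{d\in W_{\D}}\|[d,z]\|_2+\kappa\max_j\|[u_j,z]\|_2.
\end{aligned}
\end{equation}
So \eqref{gap} holds, with constant $\kappa+1$, for the finite set $W_{\D}\cup\{u_1,\ldots,u_m\}\subseteq\A'\cap\M$.

It remains to find $w$. Since $\A$ is separable, the image of $\mathcal G$ in $\operatorname{Aut}(\A,\tau)$ is separable in the topology of pointwise $2$-norm convergence. Hence some countable subgroup $\mathcal G_0\subseteq\mathcal G$ acts ergodically on $\A$. Realize this action on a standard probability space $X$ with $\A=L^\infty(X)$. The full group of an ergodic probability measure preserving action of a countable group contains an ergodic transformation $T$. For nonatomic $X$, see \cite[Theorem 3.5]{Kechris}; otherwise $X$ is a single finite orbit, and we take a cyclic permutation. Thus there is a measurable partition $(X_g)_{g\in\mathcal G_0}$ of $X$ such that $T$ agrees with $g$ on $X_g$. The strongly convergent sum $w=\sum_gg\,1_{X_g}$ is a unitary in $\M$ that normalizes $\A$ and implements $T$. Proposition \ref{obstruction} completes the proof.
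\end{proof}

We now exhibit a factor with property $\Gamma$ to which these propositions apply. As in the example of Dixmier and Lance \cite{DL}, its central sequence algebra is nontrivial and abelian.

\begin{example}\label{example}
Let $X=\{0,1\}^{\NNN}$ with the uniform product measure, and let $\A=L^\infty(X)$. Let $T$ be the odometer, that is, addition of $1$ with carry; it is ergodic. Let the free group $\FFF_3=\langle a,b,c\rangle$ act on $X$, with $a$ and $b$ acting trivially and $c$ acting by $T$. Put
\[
\M=\A\rtimes\FFF_3,
\]
with canonical unitaries $u_g$. We claim that
\begin{equation}\label{sixteen}
\|z-E_{\A}(z)\|_2\le16\max\{\|[u_a,z]\|_2,\|[u_b,z]\|_2\}\qquad(z\in\M).
\end{equation}

The argument is that of Murray and von Neumann \cite{MvN}. Write $z=\sum_gz_gu_g$ with $z_g\in\A$. Let $\rho$ be the left side of \eqref{sixteen}, and let $\delta$ be the maximum on the right. For $Y\subseteq\FFF_3$, put $\nu(Y)=(\sum_{g\in Y}\|z_g\|_2^2)^{1/2}$. Since $a$ and $b$ act trivially on $\A$,
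\[
|\nu(tYt^{-1})-\nu(Y)|\le\delta\qquad\text{for }t\in\{a^{\pm1},b^{\pm1}\}.
\]
Let $S$ be the set of reduced words beginning with $a$ or $a^{-1}$. The sets $S$ and $aSa^{-1}$ cover $\FFF_3\setminus\{1\}$, so $\rho\le\sqrt2(\nu(S)+\delta)$. The sets $S$, $bSb^{-1}$ and $b^{-1}Sb$ are disjoint subsets of $\FFF_3\setminus\{1\}$, so $\rho\ge\sqrt3(\nu(S)-\delta)$. Hence $(1/\sqrt2-1/\sqrt3)\rho\le2\delta$, which proves \eqref{sixteen}.

By \eqref{sixteen}, the center of $\M$ lies in $\A$, and so it is trivial by ergodicity. Thus $\M$ is a separable type ${\rm II}_1$ factor. The functions $r_n(\xi)=(-1)^{\xi_n}$ are unitaries of trace zero that commute with $\A$, $u_a$ and $u_b$. The odometer changes the $n$-th coordinate only on a set of measure $2^{1-n}$, so $\|[u_c,r_n]\|_2\to0$. Therefore $\|[z,r_n]\|_2\to0$ for every $z\in\M$, and $\M$ has property $\Gamma$.

Nevertheless, Proposition \ref{obstruction} shows that
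\[
\max\{\|[u_a,p]\|,\|[u_b,p]\|,\|[u_c,p]\|\}>\frac1{48}
\]
for every projection $p\ne0,I$ in $\M$. The subalgebra $\Q=\A'\cap\M$ contains $\A$, $u_a$ and $u_b$ and is normalized by $u_c$, so it is regular. By \eqref{sixteen}, it has spectral gap and $\Q'\cap\M=\A$.
\end{example}

\begin{theorem}\label{main}
Let $\M$ be a type ${\rm II}_1$ factor. Then $\Red(\M)$ is either dense, or nowhere dense and not closed.
\begin{enumerate}[label={\rm(\roman*)}]
\item The first case holds if $\M$ is McDuff, in particular if $\M=\R$.
\item The second case holds if $\M$ has a regular von Neumann subalgebra $\Q$ with spectral gap such that $\Q'\cap\M$ is separable and not of type ${\rm II}_1$.
\end{enumerate}
The hypothesis of {\rm(ii)} is satisfied by all non-$\Gamma$ factors and by some separable factors with property $\Gamma$.
\end{theorem}

\begin{proof}
The alternative is Theorem \ref{dichotomy}, and (i) is contained in Theorem \ref{mcduff}. Statement (ii) follows from Proposition \ref{regular} and Theorem \ref{dichotomy}. For a non-$\Gamma$ factor take $\Q=\M$. Example \ref{example} provides a separable factor with property $\Gamma$.
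\end{proof}

\begin{corollary}\label{classification}
Let $\M$ be a separable type ${\rm II}_1$ factor generated by an increasing sequence $(\Q_n)$ of regular von Neumann subalgebras with spectral gap in $\M$. Then $\Red(\M)$ is dense if $\M$ is McDuff, and nowhere dense otherwise.
\end{corollary}

\begin{proof}
If every $\Q_n'\cap\M$ is of type ${\rm II}_1$, choose a unital copy of $M_2(\CCC)$ in each. These define a copy of $M_2(\CCC)$ in $\M'\cap\M^\omega$, so $\M$ is McDuff. Consequently, if $\M$ is not McDuff, then Theorem \ref{main}(ii) applies to some $\Q_n$. The other assertion is Theorem \ref{main}(i).
\end{proof}

The corollary covers $\R$, with matrix algebras $\Q_n$, and all separable non-$\Gamma$ factors, with $\Q_n=\M$. It also covers the factor in Example \ref{example}, as we now check.

\begin{remark}
In Example \ref{example}, let $\A_n\subseteq\A$ consist of the functions of the coordinates after the $n$-th, and let $\Q_n=\A_n'\cap\M$. Let $f_n$ be the indicator function of $\{\xi_1=\cdots=\xi_n=0\}$. The elements $u_c^sf_nu_c^{-t}$, $0\le s,t<2^n$, are matrix units of an algebra $\D_n\subseteq\Q_n$. The unitary $u_c$ is a $2$-norm limit of elements of $\bigcup_n\D_n$, so the $\Q_n$ generate $\M$. Since $E_{\A_n}=E_{\D_n'\cap\M}E_{\A}$, inequality \eqref{sixteen} and the estimate in \eqref{combine} show that $\Q_n$ has spectral gap, with relative commutant $\A_n$. Finally, the permutation matrices in the algebras $\D_l$ that flip a single coordinate normalize $\A_n$, and hence $\Q_n$. Together with $\Q_n$ they generate $\M$, so $\Q_n$ is regular.
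\end{remark}

\begin{remark}
We do not know whether a separable type ${\rm II}_1$ factor in which the reducible operators are dense must be McDuff. Separability cannot be omitted from this question. If $\M$ is the factor of Example \ref{example}, then every operator in $\M^\omega$ is reducible, because $\M$ has property $\Gamma$ (see \cite[Section 5]{ShenShi}). But $\M^\omega$ is not McDuff, since otherwise lifting matrix units would show that $\M$ is McDuff, contrary to Theorem \ref{main}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AG} H. Ando and I. Goldbring, \emph{Fullness of ${\rm II}_1$ factors is preserved under ultraproducts}, arXiv:2612.22393.

\bibitem{Arveson} W. Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem{Berg} I. D. Berg, \emph{On approximation of normal operators by weighted shifts}, Michigan Math. J. \textbf{21} (1975), 377--383.

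\bibitem{CPSS} E. Christensen, F. Pop, A. M. Sinclair and R. R. Smith, \emph{Hochschild cohomology of factors with property $\Gamma$}, Ann. of Math. (2) \textbf{158} (2003), 635--659.

\bibitem{Connes} A. Connes, \emph{Classification of injective factors}, Ann. of Math. (2) \textbf{104} (1976), 73--115.

\bibitem{Dixmier} J. Dixmier, \emph{Quelques propri\'et\'es des suites centrales dans les facteurs de type ${\rm II}_1$}, Invent. Math. \textbf{7} (1969), 215--225.

\bibitem{DL} J. Dixmier and E. C. Lance, \emph{Deux nouveaux facteurs de type ${\rm II}_1$}, Invent. Math. \textbf{7} (1969), 226--234.

\bibitem{ER} E. G. Effros and J. Rosenberg, \emph{$C^*$-algebras with approximately inner flip}, Pacific J. Math. \textbf{77} (1978), 417--443.

\bibitem{FJMS} J. Fang, C. Jiang, M. Ma and R. Shi, \emph{A formal representation of shift structures in the hyperfinite type ${\rm II}_1$ factor}, arXiv:2610.22028.

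\bibitem{GePopa} L. Ge and S. Popa, \emph{On some decomposition properties for factors of type ${\rm II}_1$}, Duke Math. J. \textbf{94} (1998), 79--101.

\bibitem{HMS} D. Hadwin, M. Ma and J. Shen, \emph{Voiculescu's theorem in properly infinite factors}, arXiv:2403.05799.

\bibitem{Hal} P. R. Halmos, \emph{Ten problems in Hilbert space}, Bull. Amer. Math. Soc. \textbf{76} (1970), 887--933.

\bibitem{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless $C^*$-algebra}, Amer. J. Math. \textbf{121} (1999), 359--413.

\bibitem{Kechris} A. S. Kechris, \emph{Global aspects of ergodic group actions}, Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.

\bibitem{KR} E. Kirchberg and M. R{\o}rdam, \emph{Central sequence $C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. \textbf{695} (2014), 175--214.

\bibitem{McDuff} D. McDuff, \emph{Central sequences and the hyperfinite factor}, Proc. London Math. Soc. (3) \textbf{21} (1970), 443--461.

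\bibitem{MvN} F. J. Murray and J. von Neumann, \emph{On rings of operators. IV}, Ann. of Math. (2) \textbf{44} (1943), 716--808.

\bibitem{OZ} C. L. Olsen and W. R. Zame, \emph{Some $C^*$-algebras with a single generator}, Trans. Amer. Math. Soc. \textbf{215} (1976), 205--217.

\bibitem{Ozawa} N. Ozawa, \emph{The hyperfinite ${\rm II}_1$ factor is not quasidiagonal}, arXiv:2609.08892.

\bibitem{Popa} S. Popa, \emph{On the classification of inductive limits of ${\rm II}_1$ factors with spectral gap}, Trans. Amer. Math. Soc. \textbf{364} (2012), 2987--3000.

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{ShenShi} J. Shen and R. Shi, \emph{Reducible operators in non-$\Gamma$ type ${\rm II}_1$ factors}, arXiv:1907.00573.

\bibitem{Sherman} D. Sherman, \emph{Divisible operators in von Neumann algebras}, Illinois J. Math. \textbf{54} (2010), 567--600.

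\bibitem{SS} A. M. Sinclair and R. R. Smith, \emph{Finite von Neumann algebras and masas}, London Math. Soc. Lecture Note Ser. 351, Cambridge Univ. Press, 2008.

\bibitem{TW} A. S. Toms and W. Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 3999--4029.

\bibitem{Voi} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann theorem}, Rev. Roumaine Math. Pures Appl. \textbf{21} (1976), 97--113.

\end{thebibliography}

\end{document}
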